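\documentclass[a4paper,12pt]{article}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The Hopf property, subgroups of bounded rank and automorphisms of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $m$ there is a number $n(m)$ such that the free
Burnside group $B(m,n)$ is Hopfian whenever all prime divisors of $n$ exceed
$n(m)$. If $n>n(m)$ is prime, then every $m$-generated subgroup of a free
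Burnside group of exponent $n$ is itself a free Burnside group. For these
exponents this answers questions of S.V.~Ivanov. Moreover, every automorphism
of $B(m,n)$ is induced by an automorphism of the group obtained from the
absolutely free group by freely adjoining all roots of degrees prime to $n$.
\end{abstract}

\paragraph{Introduction.}
A group $G$ is called \emph{Hopfian} if every endomorphism of $G$ onto itself
is an automorphism. When $G$ is relatively free of finite rank $m$, its
endomorphisms correspond to $m$-tuples of elements, and the Hopf property says
that every generating $m$-tuple is a basis. This is the first thing one needs
to know in order to locate $Aut(G)$ inside the semigroup $End(G)$.

In 1921 J.~Nielsen proved that a finitely generated subgroup of an absolutely
free group is free, and that each of its generating sets of least size is a
basis. By a theorem of A.I.~Mal'cev all finitely generated residually finite
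groups are Hopfian, which covers the free nilpotent and free solvable groups
of finite rank. On the other hand, S.V.~Ivanov and A.M.~Storozhev \cite{IS}
constructed non-Hopfian relatively free groups of finite rank.

\medskip
These results leave out the free Burnside groups $B(m,n)=F_m/F_m^n$. For $m>1$
and odd $n\ge665$ they are infinite by the theorem of S.I.~Adian \cite{A}, and
hence, by the solution of the restricted Burnside problem, not residually
finite. V.S.~Atabekyan showed that for odd $n\ge1003$ the group $Aut(B(m,n))$
is complete and induces all automorphisms of $End(B(m,n))$ (see \cite{At14}),
and that every non-cyclic subgroup of $B(m,n)$ \emph{contains} a copy of
$B(\infty,n)$ \cite{At09}. R.~Coulon \cite{C13} found free subgroups in
$Out(B(m,n))$. But the analogues of Nielsen's theorems were missing.
S.V.~Ivanov asked whether $B(m,n)$ is Hopfian for large odd $n$, whether its
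$2$-generated subgroups are Burnside products of cyclic groups, and whether
its retracts are free \cite[Problem 11.36]{Kou}. A.Yu.~Olshanskii asked for a
description of its automorphisms \cite[Problem 8.53]{Kou}.

The closest earlier work is that of R.~Coulon and Z.~Sela \cite{CSe}. For a
torsion-free hyperbolic group $\Gamma$ and odd $n$ large in terms of $\Gamma$,
they proved that $\Gamma/\Gamma^n$ is Hopfian if no quotient of $\Gamma$ splits
over an abelian group. They also lifted the automorphisms of $\Gamma/\Gamma^n$
to $\Gamma$ when $\Gamma$ is one-ended and has no essential root splitting.
Both hypotheses exclude free groups. They record the Hopf property of $B(m,n)$
as open, and single out the extraction of roots as a major obstacle to their
method.

\paragraph{Preliminaries and the main results.}
Call a tuple $x_1,\dots,x_j$ in a group of exponent $n$ \emph{regular} if the
subgroup $\langle x_1,\dots,x_j\rangle$ has no generating $j$-tuple containing
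an element of order less than $n$. For prime $n$ this just means that the
subgroup cannot be generated by $j-1$ elements. A basis of $B(j,n)$ is regular,
as one sees in the abelianization. We prove the converse.

\begin{thm}\label{main}
For every $m>1$ there is a number $n(m)$ with the following property. If all
prime divisors of $n$ exceed $n(m)$, then every regular tuple of length
$j\le m$ in a free Burnside group of exponent $n$ and of any rank is a basis
of a subgroup isomorphic to $B(j,n)$.
\end{thm}

An $m$-tuple which generates $B(m,n)$ modulo the commutator subgroup is
regular. This gives

\begin{cor}
If all prime divisors of $n$ exceed $n(m)$, then $B(m,n)$ is Hopfian.
Moreover, every endomorphism of $B(m,n)$ which is surjective modulo the
commutator subgroup is injective.
\end{cor}

Applying Theorem \ref{main} to generating sets of least size, we get

\begin{cor}\label{NS}
If $n>n(m)$ is prime, then every $m$-generated subgroup of a free Burnside
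group of exponent $n$ is a free Burnside group. In particular, all retracts of
$B(m,n)$ are free Burnside groups, and any two non-commuting elements of a
free Burnside group of prime exponent $n>n(2)$ are a basis of a copy of
$B(2,n)$.
\end{cor}

The bound in Corollary \ref{NS} has to depend on $m$. Indeed, by
A.I.~Kostrikin's theorem $B(2,n)$ has a least subgroup of finite index, and
this subgroup is finitely generated, non-trivial and perfect.

Let $\Z_{(n)}$ be the ring of rational numbers with denominators prime to $n$.
Let $\F_j$ be the free $\Z_{(n)}$-group of rank $j$, that is, the free object
in the class of groups in which roots of all degrees prime to $n$ exist and
are unique \cite{Bau}. Groups of exponent $n$ belong to this class, and
$\F_j/\F_j^n=B(j,n)$. The map $Aut(F_m)\to Aut(B(m,n))$ is not onto, since its
image misses the automorphism squaring one generator. It turns out that roots
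account for everything that is missing.

\begin{thm}\label{aut}
If all prime divisors of $n$ exceed $n(m)$, then the natural homomorphism
$Aut(\F_m)\to Aut(B(m,n))$ is onto.
\end{thm}

We do not treat exponents with a small prime divisor, and we do not know
whether the bound for the Hopf property can be made independent of $m$.

\medskip
The proof works in the hyperbolic groups $G_k$ approximating $B(m,n)$. We use
a Nielsen reduction in the manner of G.N.~Arzhantseva and A.Yu.~Olshanskii
\cite{AO} and of I.~Kapovich and R.~Weidmann \cite{KW}. It applies to
subgroups closed under roots. Adjoining a root costs an extra generator, and a
direct induction would lose one generator at each step. We avoid this loss by
lifting a subgroup, together with all roots of its elements, to an iterated
root extension of $F_m$, where ranks can be computed. The lifting is inspired
by the canonical representatives of E.~Rips and Z.~Sela \cite{RS}. It uses the
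rectification of residues by Dirichlet's theorem (see \cite{BLR}), and the
idea of T.~Delzant and L.~Potyagailo \cite{DP} of sending vertices to infinity
to keep the complexity bounded. Lemma \ref{fill} is a uniform analogue of the
results on fillings of quasiconvex subgroups in \cite{AGM}.

From now on $m>1$ is fixed and $B=B(m,n)$. A \emph{constant}, or $O(1)$,
depends only on $m$ unless other parameters are indicated. It never depends on
$n$ or $k$. The words ``$n$ is large'' mean that the least prime divisor of
$n$ is large.

\paragraph{Roots and enlargements.}
By a \emph{root} we always mean a root of degree prime to $n$. A subgroup is
\emph{closed} if it contains all roots of its elements, and $\cl(x)$ is the
least closed subgroup containing the tuple $x$. The group $\F_j$ is the
closure of its basis. Put $\beta(V)=V/V^n$. A $j$-tuple $x$ in $V$ defines a
homomorphism $e_x:\F_j\to\beta(V)$.

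\begin{lem}\label{hopfF}
The group $\F_j$ is Hopfian.
\end{lem}

\begin{proof}
The group $\F_j$ embeds in the free $\mathbb Q$-group \cite{MR}, which is
residually torsion-free nilpotent by a theorem of A.~Jaikin-Zapirain \cite{J}.
The largest torsion-free nilpotent quotient of $\F_j$ of a given class is the
isolator of a finitely generated subgroup, so it has finite Hirsch length. A
surjective endomorphism of $\F_j$ therefore induces an injective map on each
of these quotients.
\end{proof}

The groups $G_k$, $\wt G$ and the towers considered below come with
homomorphisms to $B$, and their elements of finite order have order dividing
$n$. Our maps between them commute with the maps to $B$ and are injective on
finite subgroups. A tuple in such a group is called regular if its image in
$B$ is regular.

A subgroup of $V'$ is \emph{saturated} if it is closed in $V'$ and contains
every finite cyclic subgroup of $V'$ which it meets non-trivially. For
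example, free factors are saturated. We call $V'$ a \emph{radical extension}
of a subgroup $V$ if $V$ lies in no proper saturated subgroup of $V'$.

\begin{defn}
A $j$-tuple $y$ is an \emph{enlargement} of a $j$-tuple $x$, written
$x\preceq y$, if $\langle y\rangle$ is a radical extension of
$\langle x\rangle$ and, in case $x$ is regular, $e_x=e_y\circ\varphi$ as maps
to $\beta(\langle y\rangle)$ for some $\varphi\in Aut(\F_j)$. A tuple $y$ is
\emph{free} if $\beta(\langle y\rangle)$ is a free Burnside group with the
non-identity entries of $y$ as a basis.
\end{defn}

An enlargement of a regular tuple generates the same subgroup of $B$, so it is
regular. A subtuple of a regular tuple is regular too. It follows that
$\preceq$ is transitive and is preserved by our maps, and that enlarging a
subtuple enlarges the whole tuple. Nielsen transformations also give
enlargements.

A \emph{tower over} a group $\Gamma$ is a group $T$ obtained from $T_0=F_m$ by
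finitely many steps
$$T_{i+1}=\langle T_i,b_i\mid b_i^{D_i}=a_i\rangle,\qquad
1\ne a_i\in T_i,\quad (D_i,n)=1,$$
together with an epimorphism $\pi:T\to\Gamma$ sending every $b_i$ to an
element of finite order.

\begin{lem}\label{tower}
For every tuple $x$ in a tower $T$, the group $\pi(\cl(x))$ is generated by an
enlargement of $\pi(x)$.
\end{lem}

\begin{proof}
Let a closed subgroup $U$ of $T_{i+1}$ act on the Bass--Serre tree of the last
amalgam. If $U$ meets a conjugate of $\langle b_i\rangle$ non-trivially, the
intersection has index prime to $D_i$ in it. So the corresponding vertex
becomes a leaf of the quotient graph. All edges not ending in such leaves have
trivial groups. Hence $U$ is obtained by freely adjoining roots to a free
product of a free group and closed subgroups of conjugates of $T_i$.

By induction, $U=\cl(x)$ is obtained from a free subgroup $\Phi$ by several
rounds of free adjunction of roots, each root being conjugate to a power of
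some $b_i$. Consequently $\pi(U)=\pi(\Phi)$, and every homomorphism from $\Phi$
to a $\Z_{(n)}$-group extends uniquely to $U$. A homomorphism $U\to\Z/n\Z$ is
determined by its values on $x$, so the rank of $\Phi$ is at most the length
$j$ of $x$. Let $y$ be a basis of $\Phi$, completed to a $j$-tuple by identity
entries. Then $\langle\pi(y)\rangle=\pi(U)$ is a radical extension of
$\langle\pi(x)\rangle$, with the same image in $B$.

If $x$ is regular, then $\Phi$ has rank $j$. Let $\iota:U\to\F_j$ send $y$ to
the basis, and let the endomorphism $\varphi$ of $\F_j$ send the basis to
$\iota(x)$. The image of $\varphi$ is closed, so it contains $\iota(U)$ and
hence the basis. By Lemma \ref{hopfF}, $\varphi$ is an automorphism. Finally,
$e_{\pi(x)}=e_{\pi(y)}\circ\varphi$ by the uniqueness of extensions.
\end{proof}

\paragraph{The approximating groups.}
We use the construction of T.~Delzant and M.~Gromov \cite{DG} in the form
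given by R.~Coulon \cite{C14}. The uniform acylindricity is
\cite[Proposition 10.1]{CSt}. For large odd $n$ the following holds.

\medskip
(A) The group $B$ is the direct limit of epimorphisms
$F_m=G_0\to G_1\to\cdots$. The group $G_k$ acts properly and cocompactly on a
proper geodesic $\delta$-hyperbolic space $X_k$, where $\delta$ is a constant
and $X_0$ is a rescaled Cayley tree. Elementary subgroups of $G_k$ are cyclic,
and the finite ones have order dividing $n$. The actions are acylindrical with
parameters independent of $k$ and $n$. In particular, the stable translation
lengths of elements of infinite order are bounded below by a positive
constant.

\medskip
(B) Write $G=G_k$ and $\bar G=G_{k+1}$. Let $X$ be $X_k$ with the metric
multiplied by a certain constant $\lambda<1$. Let $\langle a_c\rangle$ run over
the maximal infinite cyclic subgroups of $G$ whose generators have translation
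length at most a certain constant. They form finitely many conjugacy classes,
and we choose the generators $a_c$ equivariantly. Then $\bar G=G/N$, where $N$
is generated by all $a_c^n$.

Each $a_c$ has an invariant cylinder $Y_c\subset X$ at Hausdorff distance
$O(1)$ from its axis, whose intrinsic metric differs from $d_X$ by $O(1)$. For
$\rho>0$ let $\dot X$ be obtained from $X$ by attaching along each $Y_c$ a
hyperbolic cone of radius $\rho$ with apex $c$, and let $\bar X=\dot X/N$.
Then $X_{k+1}$ is $\bar X$ for a certain constant radius $\rho_0$.

\medskip
(C) A point of a cone is a pair $(y,r)$, where $y\in Y_c$ is its
\emph{direction}, $r$ is its distance to $c$, and $\rho-r$ is its
\emph{depth}. The angle between two directions is their distance in $Y_c$
divided by $\sinh\rho$. A geodesic of a cone passes through the apex exactly
when the angle between its ends is at least $\pi$. Two points of $X$ at
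distance $u<2\rho$ in $\dot X$ are at distance at most $\pi\sinh(u/2)$ in $X$.

\medskip
(D) If $\rho\ge\rho_0$ and $n$ is large in terms of $\rho$, then $\dot X$ and
$\bar X$ are geodesic and $\delta$-hyperbolic, and the stabilizer in $\bar G$
of an apex is $\langle a_c\rangle/\langle a_c^n\rangle$. A non-trivial element
of $N$ moves each point of $\dot X$ by at least $\min(2r,\rho/5)$, where $r$ is
the distance from this point to the set of apices. This is the small
cancellation theorem of \cite{C14}, stated in this form in
\cite[Theorem 2.20]{CFH}. The only one of its hypotheses involving $\rho$ is a
lower bound for the translation lengths of the $a_c^n$.

\medskip
We shall use auxiliary radii $\rho$, always large compared with the constants
at hand. \emph{Constants do not depend on $\rho$ unless we say so.} The space
$\bar X$ is proper, and it is equivariantly quasi-isometric to $X_{k+1}$ with
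constants depending on $\rho$.

Let $\omega_c$ be the stable translation length of $a_c^n$ in $X$. For
$x,y\in X$ let $d_c(x,y)$ be the distance between their projections to $Y_c$.
It is defined up to $O(1)$.

\begin{lem}\label{cone}
{\rm(a)} Let $Z\subset X$ be $10\delta$-quasiconvex. Every geodesic of $\dot X$
with ends in $Z$ lies $O(1)$-close to the union of $Z$ and the points $(y,r)$
with $d_X(y,Z)=O(1)$. So a point of $X$ which is $O(1)$-close to such a
geodesic is $O(1)$-close to $Z$ in $X$.

{\rm(b)} If $x,y\in X$ and $d_c(x,y)\le0.8\,\omega_c$ for all $c$, then a
geodesic $[x,y]$ of $\dot X$ projects to a $\rho/100$-local geodesic of
$\bar X$. In particular, $y\ne hx$ for $1\ne h\in N$.

{\rm(c)} There is a constant $L$ such that, for any two points of $\bar X$ at
distance $L$, the number of elements of $\bar G$ moving both by at most
$100\delta$ is bounded in terms of $\rho$.
\end{lem}

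\begin{proof}
(a) Extend the projection $X\to Z$ to $\dot X$ as follows. If
$d_X(Y_c,Z)>100\delta$, the projection of $Y_c$ has diameter $O(1)$, and we
send the cone to one of its points. Otherwise we send $(y,r)$ to $(y',r)$,
where $y'\in Y_c$ is $O(1)$-close to the projection of $y$. On $X$ and on each
cone this map increases distances by at most $O(1)$. By (C) it is coarsely
Lipschitz on $\dot X$ with constants $O(1)$. It moves the points of its image
by $O(1)$, and a coarse Lipschitz retract of a hyperbolic space is
quasiconvex. The last assertion follows from (C).

(b) Otherwise there are $u,v\in[x,y]$ and $h\in N$ with
$d(u,hv)<d(u,v)\le\rho/100$. By (D), $u$ and $v$ are close to an apex $c$ and
$1\ne h\in\langle a_c^n\rangle$. The angle between $u$ and $hv$ is less than
$\pi$, so the directions of $u$ and $v$ are at least $\omega_c-\pi\sinh\rho$
apart. Thus $[x,y]$ passes through $c$, entering and leaving the cone in these
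directions. By (a) both directions are $O(1)$-close to a geodesic of $X$ from
$x$ to $y$. Hence $d_c(x,y)>0.8\,\omega_c$.

(c) Such elements move the segment between the two points by at most
$200\delta$. Suppose the segment reaches depth more than $200\delta$ in a cone.
Then they fix its apex. The segment contains a point of this cone at distance
at least $L/2$ from the apex, so they are rotations through angles less than
$\pi$, and there are $O(\sinh\rho)$ of those. In the remaining case the segment
and the elements lift to $\dot X$ by (D), and we apply (C) and the
acylindricity of $G$.
\end{proof}

\paragraph{Controlled subgroups.}
A subgroup of $G_k$ is \emph{$R$-generated} if it is generated by some set of
elements moving one point of $X_k$ by at most $R$.

\begin{defn}
A subgroup $V\le G_k$ is \emph{$Q$-controlled} if there is a non-empty
$V$-invariant $10\delta$-quasiconvex set $Z\subset X_k$ such that $Z/V$ has
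diameter at most $Q$ and, for any two points at distance at least $Q$, there
are at most $Q$ cosets $gV$ for which both points are $100\delta$-close to
$gZ$.
\end{defn}

Such a subgroup is generated by elements moving any given point of $Z$ by at
most $2Q+O(1)$. Up to a change of $Q$, the property is invariant under
equivariant quasi-isometries.

\begin{lem}\label{fill}
There is a constant $Q_*$ with the following property. Let $V\le G$ be closed
and $Q$-controlled by a set $Z$, where $Q\ge Q_*$, and let $\bar V$ be its
image in $\bar G$. Let $N_V$ be generated by the $a_c^n$ with $a_c\in V$. Let
$n$ be large in terms of $Q$, $\rho$ and a number $\varepsilon$.

{\rm(a)} If $a_c\notin V$, then the projection of $Z$ to $Y_c$ has diameter
$O(Q)$, and $V\cap\langle a_c\rangle=1$.

{\rm(b)} If $x,z\in X$ are $\varepsilon$-close to $Z$, $h\in N$, and
$d_c(x,hz)\le0.7\,\omega_c$ for all $c$, then $h\in N_V$. In particular,
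$V\cap N=N_V$ and $\beta(\bar V)=\beta(V)$.

{\rm(c)} The subgroup $\bar V$ of $G_{k+1}$ is $Q$-controlled.

{\rm(d)} There is $Q'$, depending on $Q$ but not on $\rho$, such that the
following holds for $\rho$ large in terms of $Q$. Let $Z^+\subset\dot X$ be the
closed $Q'$-neighbourhood of the union of $Z$ and the cones with $a_c\in V$.
Its image $\bar Z^+\subset\bar X$ is $10\delta$-quasiconvex and contains every
point moved at most $100\delta$ by a non-trivial element of $\bar V$.
\end{lem}

\begin{proof}
(a) If the projection is longer than a large multiple of $Q$, then the sets
$a_c^iZ$, $0\le i\le Q$, all run along one long segment of the axis. So
$a_c^i\in V$ for some $0<i\le Q$. As $i$ is prime to $n$, we get $a_c\in V$. If
$V\cap\langle a_c\rangle\ne1$, the projection is unbounded.

(b) Choose $g\in N_V$ minimizing $d_X(gz,hz)$. If $a_c\in V$, then
$d_c(gz,hz)\le0.6\,\omega_c$, for otherwise one of $a_c^{\pm n}g$ would do
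better. If $a_c\notin V$, then
$d_c(gz,hz)\le0.7\,\omega_c+O(Q+\varepsilon)$ by (a). So $g=h$ by Lemma
\ref{cone}(b). For $h\in V\cap N$ take $x=hz$ with $z\in Z$.

(c) Let $Z_0$ be the image of $Z$ in $X/N$. Given $z,z'\in Z$, minimize
$d_X(z,gz')$ over $g\in N_V$ and apply Lemma \ref{cone}(b). We obtain:

$(*)$ \emph{every geodesic of $\bar X$ with ends in $Z_0$ is $O(1)$-close to
the image of a geodesic of $\dot X$ with ends in $Z$.}

For the rest of (c) let $\rho$ be a fixed large constant. Let
$\bar Z\subset X_{k+1}$ be the union of the geodesics with ends in $Z_0$. By
$(*)$, Lemma \ref{cone}(a) and the stability of quasigeodesics, it is
$O(1)$-close to $Z_0$. So $\bar Z/\bar V$ has diameter at most
$\lambda Q+O(1)\le Q$.

Take two points of $X_{k+1}$ at distance at least $Q$, and consider the cosets
$\bar g\bar V$ for which both are $100\delta$-close to $\bar g\bar Z$. On the
corresponding geodesic of $\bar X$ move inwards by a large constant from both
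ends, to points $\bar x,\bar y\in X/N$. By $(*)$ and Lemma \ref{cone}(a), they
are $O(1)$-close in $X/N$ to each of the sets $\bar gZ_0$. Choose lifts
$x,y\in X$ at least possible distance. Then $d_X(x,y)\ge Q-O(1)$ and
$d_c(x,y)\le0.6\,\omega_c$ for all $c$. Lift each coset to a coset $gV$ with
$x$ close to $gZ$. By (b), applied to $gVg^{-1}$, the point $y$ is close to
$gZ$ as well. So all these sets $gZ$ run along one segment whose length in
$X_k$ is at least $Q/\lambda-O(1)\ge Q$. Hence there are at most $Q$ cosets.

(d) Let $W$ be the image in $\bar X$ of the union of $Z$ and the cones with
$a_c\in V$. By (a) and Lemma \ref{cone}(a), a geodesic of $\dot X$ with ends in
$Z$ spends length $O(Q)$ in any other cone. So $W$ is $O(Q)$-quasiconvex by
$(*)$, and its large neighbourhoods are $10\delta$-quasiconvex.

Suppose $1\ne\bar v\in\bar V$ moves by at most $100\delta$ a point at distance
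more than $Q'$ from $W$. Let $\sigma$ be the initial part, of length $Q'$, of a
shortest geodesic from $W$ to this point. Then $\bar v$ moves $\sigma$ by
$O(Q)$, and its second half by at most $200\delta$. By (D), $\sigma$ lifts to a
segment starting near $Z$, and $\bar v$ lifts to an element $v$ with the same
displacements. By (b), $v\in V$. If the end of the lifted segment had depth
more than $200\delta$ in a cone, then $v$ would fix its apex $c$, and
$a_c\in V$ by (a). This is impossible, since $\sigma$ leaves $W$. So $v$ moves
by $O(1)$ a point of $X$ at distance at least $Q'-O(1)$ from $Z$. As $v$
preserves $Z$, any fixed number of its first powers almost fix a long part of
a shortest geodesic from this point to $Z$. The order of $v$ is at least the
least prime divisor of $n$, so for large $Q'$ this contradicts acylindricity.
\end{proof}

\paragraph{Connections and the inductive statement.}
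A \emph{point} of a group is an element $p$ of infinite order whose
centralizer is $\langle p\rangle$. The points of $G_k$ are the generators of
its maximal infinite cyclic subgroups. We identify them with their attracting
fixed points at infinity.

\begin{defn}
Let $\pi:T\to\Gamma$ be an epimorphism, and let $\Omega$ be a conjugation
invariant set of points of $\Gamma$ (all points, if $\Gamma=G_k$). A
\emph{connection} consists of the following data, both invariant under
conjugation in $T$.

{\rm(i)} For each $p\in\Omega$, one $\ker\pi$-conjugacy class of points of $T$
mapping to $p$. They are called the \emph{lifts} of $p$.

{\rm(ii)} A reflexive symmetric relation of being \emph{linked} on the set of
lifts, such that each lift is linked to exactly one lift of each $q\in\Omega$.
\end{defn}

Note that $\ker\pi$ acts simply transitively on the lifts of a point.

A \emph{piece} in $\Gamma$ is a pair $(x,P)$, where $x$ is a tuple and
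$P\subset\Omega$ is finite. Its \emph{complexity} is $2|x|+|P|-2$. Put
$V=\langle x\rangle$. The \emph{support} $S$ of the piece consists of the
$V$-conjugates of the points of $P$ and of the points having a non-trivial
power in $V$. The linked pairs form a graph on the lifts of $S$, and $\ker\pi$
permutes its components transitively. The stabilizer in $\pi^{-1}(V)$ of a
component is a \emph{holonomy group} of the piece. The following properties
are immediate.
\begin{itemize}
\item If $\wt p$ lies in the component and $p^i\in V$, then $\wt p^{\,i}$ lies
in the holonomy group.
\item Two lifts in the component with $V$-conjugate images are conjugate under
the holonomy group.
\item The holonomy group can only grow when $V$ grows.
\end{itemize}

A connection \emph{fits} the piece if $S$ is empty, or if a holonomy group
lies in $\cl(\wt x)$ for some tuple $\wt x$ in $T$ with $x\preceq\pi(\wt x)$.
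In $G_k$, a piece with $|S|\le1$ or with complexity at most $0$ is fitted by
every connection. Indeed, if $S\ne\emptyset$, then either $V=1$, $|S|\le2$ and
the holonomy is trivial, or $x=(p^i)$, $S=\{p^{\pm1}\}$ and the holonomy is
$\langle\wt p^{\,i}\rangle$.

\begin{prop}\label{ind}
For every $1\le j\le m$ there is a non-decreasing function $Q_j$ such that the
following holds for large $n$ and all $k$.

$({\rm I}_k)$ Every tuple $x$ of length at most $j$ in $G_k$ has a free
enlargement $y$ generating a closed subgroup. If $\langle x\rangle$ is
$R$-generated, then $\langle y\rangle$ is $Q_j(R)$-controlled.

$({\rm II}_k)$ For every family of pieces in $G_k$ whose positive complexities
add up to at most $2j-2$, there is a tower over $G_k$ with a connection
fitting all these pieces.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Every free Burnside group of exponent $n$ and finite rank embeds in $B$
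\cite{At09}, so we may assume that the regular tuple lies in $B$. Suppose it
satisfies a relation $w=1$. Lift it to a tuple $x$ satisfying this relation in
some $G_k$, and take $y$ from $({\rm I}_k)$. The tuple $y$ is regular, so it
has no identity entries and is a basis of
$\beta(\langle y\rangle)\cong B(j,n)$. Since $e_x=e_y\circ\varphi$ and
$\varphi$ induces an automorphism of $\beta(\F_j)$, the tuple $x$ is a basis of
$\beta(\langle y\rangle)$ too. Hence $w\in F_j^n$.
\end{proof}

We prove Proposition \ref{ind} by induction on $j$ and, for given $j$, on $k$.
So assume it for smaller $j$, and assume $({\rm I}_k)$ and $({\rm II}_k)$ for
$j$. The function $Q_j$ will be specified after Lemma \ref{control}. We keep
the notation $G=G_k$, $\bar G=G_{k+1}$.

\paragraph{Nielsen reduction.}
A \emph{block} is a non-empty free tuple of non-trivial elements of $G$ which
generates a closed controlled subgroup $V$. For large $\rho$, we call the set
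$\bar Z^+$ of Lemma \ref{fill}(d) its \emph{thick set}.

Suppose that a tuple in $\bar G$ consists of the images of $s$ blocks, of $t$
single \emph{letters}, and of identity entries. The abstract free product
$A=\bar V_1*\dots*\bar V_s*F_t$ acts on $\bar X$. Take a cocompact $A$-tree
with trivial edge stabilizers, whose non-trivial vertex stabilizers are the
conjugates of the $\bar V_i$. Replace each vertex having a non-trivial
stabilizer by a copy of the corresponding translate of a thick set, and attach
the edges equivariantly. This gives a tree of spaces $\cZ$. A
\emph{realization} is an equivariant map $\cZ\to\bar X$ which is the inclusion
on each thick set and sends edges to geodesics. A \emph{broken path} is a path
in $\bar X$ which joins the images of two points of $\cZ$, following the
reduced path of the tree and crossing each thick set by a geodesic.

A maximal subtree of the quotient graph gives a new tuple, made of conjugates
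of the blocks and of stable letters. It is Nielsen equivalent to the old one.
Indeed, an automorphism of $A$ which acts on each $\bar V_i$ as a conjugation
is a product of partial conjugations and Nielsen moves on the letters.

A \emph{splitting} of a tuple is a realization of a minimal tree, with at most
$3m$ orbits of edges, from which the tuple is read in this way and which has
the following property.

\medskip
(S) \emph{For some $\Delta=O(1)$, all edges have length at least $1000\Delta$,
and every broken path is at Hausdorff distance at most $\Delta$ from each
geodesic with the same ends.}

\medskip
We also require $\Delta$ to exceed $L$, $100\delta$ and the length of an edge
of $X_0$. By (S), a closed broken path crosses no edge. So $A$ embeds in
$\bar G$, and the tuple is free by Lemma \ref{fill}(b). Also, by (S) and Lemma
\ref{fill}(d), a point moved at most $100\delta$ by a non-trivial element of
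$A$ lies in a thick set.

\begin{lem}\label{nielsen}
There are constants $Q^-$ and $R_*$ such that, for every large $\rho$, each
tuple of length at most $j$ in $\bar G$ has an enlargement $y$ of one of two
kinds:

{\rm(i)} apart from identity entries, $y$ is empty or is the image of one
block, obtained by $({\rm I}_k)$ from an $R_*$-generated subgroup;

{\rm(ii)} $y$ has a splitting with at least one edge and with
$Q^-$-controlled blocks.
\end{lem}

\begin{proof}
Start with all entries regarded as letters. Fix large constants
$\kappa_1\gg\kappa_2\gg\dots\gg\kappa_{3m+1}$, and put $\kappa_i=\kappa_{3m+1}$
for $i>3m+1$. If a realization has $\nu$ orbits of edges, its \emph{cost} is
the sum of their lengths plus $\kappa_1+\dots+\kappa_\nu$. Choose a tree and a
realization with cost within $\delta$ of the infimum. Vertices with trivial
group then have valence at least $3$, unless the quotient graph is a single
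loop. So $\nu\le3m$.

\emph{Case 1: every loop of the quotient graph, and every edge joining two
thick sets, is longer than $\kappa_1$.} Any other edge $e$ can be collapsed by
moving an end with trivial group to the other end. This saves $\kappa_\nu$ and
adds at most $6m|e|$ to the length. So all edges have length at least
$\kappa_\nu/7m$.

Up to $\delta$, each edge is a shortest geodesic between the sets or points at
its ends. Suppose that two distinct edges at a vertex fellow travel for length
$2\kappa_{\nu+1}$. If the vertex group takes one to the other, a non-trivial
element almost fixes a point outside its thick set, contrary to Lemma
\ref{fill}(d). Otherwise we can fold these initial segments. This adds one
orbit of edges and saves length $2\kappa_{\nu+1}-O(\delta)$, contrary to the
choice of the realization. Thus two consecutive edges and the geodesic between
them form a $(1,O(\kappa_{\nu+1}))$-quasigeodesic. As
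$\kappa_\nu\gg\kappa_{\nu+1}$, the local-to-global principle gives (S), with
$\Delta$ a fixed multiple of $\kappa_{\nu+1}$.

\emph{Case 2: there is such an edge of length at most $\kappa_1$.} If it is not
a loop, include it in the maximal subtree. Suppose it joins thick sets
$\bar Z_1^+$ and $\bar Z_2^+$. Then the images of $Z_1$ and $Z_2$ are at
distance at most $\kappa_1+2Q'+O(1)$, because a cone with $a_c\in V_i$ has its
base $Y_c$ close to $Z_i$. By (C), we can lift the two blocks, or the block and
the letter of the loop, so that they generate an $R$-generated subgroup of
$G$. Here $R$ depends on the control constants of the blocks, but not on
$\rho$.

Suppose the edge is a loop at a vertex with trivial group. If the vertex has
depth at most $\kappa_1$, the letter lifts to an element moving a point of $X$
by $O(1)$. Otherwise it fixes an apex $c$. Then it is either trivial or can be
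enlarged to the image of $a_c$, and again it has such a lift.

In each case apply $({\rm I}_k)$ to the lifted subtuple and set the identity
entries aside. What remains, if anything, is a new block. If the subtuple was
the whole non-identity part of the tuple, we are in case (i). Otherwise it had
length less than $j$, and the new block can be taken $Q_{j-1}(R)$-controlled.
We then repeat the argument. The number $s+2t$ has decreased, so there are at
most $2m$ rounds, and all the bounds are constants.
\end{proof}

\begin{lem}\label{control}
Let $y$ be of kind {\rm(ii)}. Suppose that $H=\langle y\rangle$ is a radical
extension of a subgroup $H_0$ generated by elements moving a point of $\bar X$
by at most $R$. Then all edges have length at most $5R+100\Delta$, and $H$ is
controlled with a constant depending only on $R$ and $\rho$.
\end{lem}

\begin{proof}
The image $Z$ of $\cZ$ is $2\Delta$-quasiconvex. Projecting to it, we find
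$o\in\cZ$ whose image is moved at most $R+10\Delta$ by the generators of $H_0$.
An edge longer than $5R+100\Delta$ contains a point $w$ at distance more than
$R+20\Delta$ from its ends and from the translate of $o$ on it, if there is
one. By (S), the paths from $o$ to its translates by the generators avoid
$Hw$. So $H_0$ stabilizes a component of $\cZ\setminus Hw$. It then lies in a
proper free factor of $H$, which is impossible.

Thus $Z/H$ has bounded diameter. It remains to bound the number of cosets $gH$
such that $gZ$ passes within $10\Delta$ of both ends of a given geodesic
$\sigma$, whose length is fixed and large in terms of $R$ and $\rho$. Consider
the broken path of $gZ$ along $\sigma$. If it crosses a whole edge $ghe$, where
$h\in H$ and $e$ is one of at most $3m$ fixed edges, then the middle half of
$ghe$ is $10\delta$-close to $\sigma$. Lemma \ref{cone}(c) bounds the number of
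such elements $gh$. Otherwise the middle third of $\sigma$ runs along one thick
set $gh\bar Z_i^+$, and Lemma \ref{fill}(c) bounds the number of such cosets
$gh\bar V_i$.
\end{proof}

We now fix the parameters. First choose a radius $\rho_1$ for which Lemma
\ref{nielsen} holds. Then choose $Q_j$ so that $Q_j(R)\ge Q_j(R_*)\ge Q_*$ for
all $R$, and so that $Q_j(R)$ exceeds the bound given by Lemma \ref{control} at
radius $\rho_1$ for an $R$-generated subgroup $H_0$. We also make it exceed the
bound for $k=0$ found below. By Lemmas \ref{fill} and \ref{control}:

\medskip
$(**)$ \emph{if Lemma \ref{nielsen} is applied at radius $\rho_1$ to an
enlargement of a tuple generating an $R$-generated subgroup, then the
resulting tuple is free and generates a $Q_j(R)$-controlled subgroup.}

\medskip
Next choose a radius $\rho_2$ large in terms of $Q^-$ and $Q_j(R_*)$. At this
radius a tuple of kind (i) has a splitting too, with a single vertex. The
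exponent $n$ is chosen last. None of these choices depends on $k$. In the next
two paragraphs $\rho=\rho_2$.

\paragraph{Angles.}
Choose equivariantly, up to adding integers, functions $t_c:Y_c\to\Z$ with
$t_c(a_cy)=t_c(y)+1$ which are coarsely Lipschitz with constants $O(1)$. For an
apex $c$ of $\bar X$ we obtain a function $t_c$ on directions, with values in
the circle $\R/n\Z$. Extend it equivariantly to all points of
$\bar X\cup\partial\bar X$ other than $c$, using the direction of a chosen
geodesic from $c$. There is $E$, depending on $\rho$, such that

\medskip
(T) \emph{$t_c$ varies by at most $E$ along any geodesic missing $c$, its ends
included.}

\medskip
Indeed, cut the geodesic at its first and last points in the ball
$B(c,\rho/4)$. The ends of each of the at most three parts are seen from $c$ at
an angle less than $\pi$.

We need a H\"older version of $t_c$ at infinity. Let $v_c$ be an equivariant
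family of visual metrics on $\partial\bar X$, with $v_c(p,q)$ comparable to
$e^{-\epsilon(p|q)_c}$ for a constant $\epsilon>0$. Choose a constant $\eta>0$
such that geodesics from $p$ to $q$ miss $c$ when $v_c(p,q)\le2\eta$. Put
$$\alpha_c(p)=t_c(p)+\inf\Big\{t_c(q)-t_c(p)+\frac{2E}{\eta}\,v_c(p,q)\ :\
v_c(p,q)\le\eta\Big\},$$
where the difference is taken in $[-E,E]$. Only the points $q$ with
$v_c(p,q)\le\eta/2$ matter for the infimum. Hence $|\alpha_c-t_c|\le E$, and
\begin{equation}\label{holder}
|\alpha_c(p)-\alpha_c(q)|\le\frac{2E}{\eta}\,v_c(p,q)
\quad\text{if}\quad v_c(p,q)\le\eta/4 .
\end{equation}
The differences $\theta_c(p,q)=\alpha_c(q)-\alpha_c(p)$ are $\bar G$-invariant.

Let $(y,P)$ be a piece in $\bar G$ with support $S$, where $|P|\le2m$ and $y$
has a splitting. Put $H=\langle y\rangle$. We extend $\cZ$ and its image $Z$ as
follows. Take the points $p\in P$ in turn. If $p$ is not in the limit set of
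the current $Z$, attach the $H$-orbit of a ray $r$ to $p$ with $d(r(u),Z)=u$.
For $1\ne h\in H$ the rays $r$ and $hr$ fellow travel for length $O(1)$ only,
since otherwise $h$ would almost fix a point outside the thick sets. So broken
paths in the extended $\cZ$ are still $\Delta'$-close to geodesics, for a
constant $\Delta'\ll\rho$. By a \emph{line} we mean a bi-infinite geodesic.
Every line joining two points of $S$ is now $\Delta'$-close to a bi-infinite
broken path.

Call the edges and rays \emph{segments}. An apex is \emph{free} if its
stabilizer in $H$ is trivial. A free apex is at distance at least $\rho-Q'$
from the thick sets. Every other apex lies with its cone in a thick set, and by
(S) it is at distance at least $\rho-2\Delta$ from the segments.

Let $W$ be the union of $Z$ and all lines joining points of $S$, with the
apices removed. For a free apex $c$ put
$$A_c=t_c\big(W\cap B(c,\rho/2)\big)\cup\alpha_c(S)\subset\R/n\Z .$$

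\begin{lem}\label{angles}
There is $C$, depending on $\rho$, such that the $H$-orbits of free apices fall
into three classes.

{\rm(a)} The set $A_c$ lies in an arc of length $C$.

{\rm(b)} The set $A_c$ is covered by $C$ arcs of length $C$. There are at most
$C$ orbits in this class.

{\rm(c)} The set $A_c$ is covered by two arcs of length $C$, and $\alpha_c(S)$
is covered by two subarcs, one in each, of length $w(c)$. The sum of $w(c)$
over the orbits in this class is at most $C$.
\end{lem}

\begin{proof}
If $d(c,Z)>10\Delta'$, no geodesic with ends in $Z\cup S$ meets $c$, and (a)
holds by (T). Consider the remaining free apices. Each of them is close to a
segment.

A broken path between two points of $Z\cap B(c,\rho/2)$ misses the thick sets.
Vertices with trivial group have valence at most $6m$, and each segment carries
the origins of at most $2m$ rays. So $Z\cap B(c,\rho/2)$ is covered by a bounded
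number of segments, each contributing at most two short arcs by (T). A ray from
$c$ to a point $p\in S$ stays close to $Z$, so $t_c(p)$ is close to one of these
arcs. By (T), the value of $t_c$ at a point of a line is close to its value at
one of the ends. Thus $A_c$ is covered by a bounded number of bounded arcs.

Let $\Sigma$ be the set of all finite ends of segments, and put
$u(c)=d(c,\Sigma)$. Modulo $H$, the origins of the rays cut the segments into a
bounded number of intervals. Broken paths are close to geodesics, so the
distance from a point of such an interval to $\Sigma$ equals, up to $O(1)$, its
distance to the nearest end of the interval. Apices are $2\rho$ apart. Hence,
for every integer $i$, there are $O(1)$ orbits of our apices with
$i\le u(c)<i+1$.

Put the apices with $u(c)<2\rho$ in class (b). Let $u(c)\ge2\rho$. Then
$Z\cap B(c,\rho/2)$ lies in one interval, and a broken path from it to a point
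of $S$ follows this interval in one of two directions for length at least
$u(c)-O(1)$. So $S$ is a union of two sets, in each of which all Gromov
products at $c$ are at least $u(c)-O(1)$. By (T) and \eqref{holder} we get (c),
with $w(c)$ a bounded multiple of $e^{-\epsilon u(c)}$.
\end{proof}

\paragraph{Lifting through one step.}
For $D$ prime to $n$, let $\wt G$ be obtained from $G$ by freely adjoining a
$D$-th root $b_c$ to one element $a_c$ in each conjugacy class. Define the other
$b_c$ by conjugation. The map $G\to\bar G$ extends to $\pi_1:\wt G\to\bar G$,
sending $b_c$ to a power of $a_c$. Let $\wt N=\ker\pi_1$.

The group $\wt G$ acts on a hyperbolic space $\wt X$ made of copies of
$\dot X$, called \emph{sheets}, with $D$ sheets glued at each apex. The sheets
and the apices are the vertices of the Bass--Serre tree $\cB$ of $\wt G$. We
have $\wt X/\wt N=\bar X$, and the displacement bound of (D) holds for $\wt N$.

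On the punctured ball around an apex $c$ of $\wt X$ define
$$\xi\big(b_c^{\,i}(y,r)\big)=i+D\,t_c(y).$$
Modulo $n$ this is $D$ times the value of $t_c$ at the image in $\bar X$. The
lifts to this ball of a point of $\bar X$ correspond bijectively to the integers
in that residue class.

For a tuple $\wt y$ in $\wt G$, let $U(\wt y)$ be the least subgroup containing
$\wt y$ whose intersection with each apex stabilizer is closed in that
stabilizer. Note that $\pi_1(U(\wt y))=\langle\pi_1(\wt y)\rangle$.

\begin{lem}\label{step}
Consider at most $2m$ pieces $(y,P)$ in $\bar G$, where $|P|\le2m$ and each $y$
has a splitting. There are $D$ prime to $n$ and a connection for $\pi_1$ such
that each piece has a holonomy group contained in $U(\wt y)$, for some tuple
$\wt y$ with $\pi_1(\wt y)=y$.
\end{lem}

\begin{proof}
\emph{Step 1: lifting angles.} For each orbit of class (b) in Lemma
\ref{angles}, choose one point in each arc. By Dirichlet's theorem there is an
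integer $d\ge1$, bounded in terms of $\rho$, which multiplies all differences
of chosen points at a common apex into $[-n/100,n/100]$ modulo $n$. Put $D=2d$.
It is prime to $n$, because $n$ is large.

For $\tau\in[n/8,n/4]$ define $\ell:\R/n\Z\to\R$ as follows. Represent $d\theta$
by a number $u\in[-\tau,n-\tau)$, and put
$$\ell(\theta)=2u\ \text{ if }u\le\tau,\qquad
\ell(\theta)=2u-n\ \text{ if }u>\tau .$$
This function is odd, $\ell(\theta)\equiv D\theta\pmod n$, and $\ell$ is locally
affine with slope $D$ except where $d\theta=\pm\tau$. Choose $\tau$ so that
$\ell$ is continuous at the countably many angles $\theta_c(p^{-1},p)$, where
$p$ is any point of $\bar G$, and on the difference of the two subarcs at each
apex of class (c). This is possible, since by Lemma \ref{angles} the forbidden
values have measure at most $8mdC<n/8$.

A \emph{chart} on a set $A\subset\R/n\Z$ is a function $\xi_c:A\to\R$ such that
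$\xi_c(t)\equiv Dt\pmod n$, and $\xi_c(t+u)=\xi_c(t)+Du$ whenever $|u|\le E$ and
both sides are defined. For every free apex of each piece there is a chart on
$A_c$ with
\begin{equation}\label{chart}
\xi_c(\alpha_c(q))-\xi_c(\alpha_c(p))=\ell(\theta_c(p,q))\qquad(p,q\in S).
\end{equation}
Indeed, in classes (a) and (b), and in class (c) when the two arcs are within
$E$ of each other, $dA_c$ has diameter at most $n/50$. Then we take
$\ell(t-t_0)$ plus a constant, with $t_0\in A_c$. In the remaining case we take
$\xi_c$ affine on each arc, and the choice of $\tau$ allows us to adjust the two
constants so that \eqref{chart} holds. We choose the charts $H$-equivariantly,
up to additive constants.

\emph{Step 2: lifting with charts.} Suppose we have a subset of $\bar X$ without
apices and, for each ball $B(c,\rho/2)$ which it meets, a chart defined on the
directions of its points in that ball. Let $w,w'$ be points of this subset at
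distance at most $\rho/100$. Call their lifts $\wt w,\wt w'$ \emph{adjacent} if
they are at distance at most $\rho/100$ and, when both lie within $\rho/2$ of an
apex,
$$\xi(\wt w')-\xi(\wt w)=\xi_c(t_c(w'))-\xi_c(t_c(w)).$$
If the angle between $w$ and $w'$ is less than $\pi$, this equation holds for
the nearest lift. So each lift of $w$ is adjacent to exactly one lift of $w'$.
Adjacency is transitive over any set of diameter at most $\rho/100$. If the set
meets a ball $B(c,\rho/4)$, this follows from the equation, and otherwise from
(D).

Consequently a path, or a tree, lying in the subset except for passages through
apices, has a unique lift extending a given lift of one point in which nearby
points are adjacent. Moreover, \emph{if two paths fellow travel within
$\rho/300$ and their lifts are adjacent at one place, then they are adjacent
everywhere.}

\emph{Step 3: the connection.} Let $p\ne q$ be any points of $\bar G$. An
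\emph{$\ell$-lift} of a line from $p$ to $q$ is a continuous lift to $\wt X$
along which $\xi$ jumps, at each apex $c$ passed, by a number within $4DE$ of
$\ell(\theta_c(p,q))$. By (T) there is exactly one possible jump. So the
$\ell$-lifts of a line form one $\wt N$-orbit. They are geodesics. The notion is
$\wt G$-invariant and, since $\ell$ is odd, independent of the orientation. If
charts satisfy \eqref{chart} for $p$ and $q$, even up to a bounded error, then
the lifts of Step 2 are the $\ell$-lifts.

Two lines with the same ends admit such charts in common. So by Step 2 each
$\ell$-lift of one is parallel to an $\ell$-lift of the other. Now compare a line
from $q$ to $p$ with a line from $p^{-1}$ to $p$. For apices $c$ tending to $p$
along them, $\theta_c(q,p)-\theta_c(p^{-1},p)$ tends to $0$ by \eqref{holder}.
The second angle takes finitely many values, and $\ell$ is continuous at all of
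them. So the tails of the two lines admit common charts, and have asymptotic
$\ell$-lifts.

Thus the ends over $p$ of all $\ell$-lifts form one $\wt N$-orbit in
$\partial\wt X$. This orbit is free. Indeed, the projection is isometric on an
$\ell$-lift, so an element of $\wt N$ fixing its end moves its far points by
$O(\delta)$, and is trivial by (D). Hence each such end is the attracting point
of a unique element over $p$, and this element is a point of $\wt G$. Take these
elements as the lifts of $p$, and link two distinct lifts if they are the ends
of an $\ell$-lift. This is a connection.

\emph{Step 4: lifting the tree of spaces.} Fix one of the pieces. For each block
let $V_i^*\le\wt G$ be generated by $V_i$ and the $b_c$ with $a_c\in V_i$. Put
$Z_i^*=V_i^*Z_i^+\subset\wt X$. We claim that
\begin{equation}\label{sep}
h\in\wt N,\quad d(Z_i^*,hZ_i^*)\le\rho/10\quad\Longrightarrow\quad h\in V_i^* .
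\end{equation}
If $Z_i^*$ comes within $0.7\rho$ of an apex, it contains the whole ball of
radius $\rho$ around it. So the two close points can be chosen at distance at
least $\rho/2$ from the apices, and then they lie in one sheet. Multiplying $h$
on both sides by elements of $V_i^*$, we may assume that $h\in N$ and that
$d_X(Z_i,hZ_i)$ is bounded in terms of $\rho$. Now Lemma \ref{fill}(b) gives the
claim. In particular, $Z_i^*/(V_i^*\cap\wt N)=\bar Z_i^+$.

We lift the part of $\cZ$ over a maximal subtree, one vertex after another.
Edges, and the stars of vertices with trivial group, are lifted by Step 2, using
the charts of Step 1. When a lifted edge arrives over a thick set $\bar Z_i^+$,
we take the $\wt N$-translate of $Z_i^*$ containing its end, and conjugate the
block accordingly. For each remaining edge we lift its stable letter so that the
end of the lifted edge matches the translated lift of its terminal vertex.
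Finally we lift the rays, in the order in which they were attached.

Let $\wt y$ consist of the conjugated blocks, the lifted letters and the identity
entries. Let $A^*$ be the abstract free product of the conjugated groups $V_i^*$
and the free group on the letters. Its image in $\wt G$ lies in $U(\wt y)$.
Spreading our lifts out by $A^*$, we get a tree of spaces $\cZ^*$ with an
equivariant map to $\wt X$. Its quotient by $K^*=\ker(A^*\to H)$ is $\cZ$, and
outside the thick sets the map is a lift in the sense of Step 2.

\emph{Step 5: the holonomy.} Let $\wt\gamma$ be an $\ell$-lift of a line $\gamma$
joining points of $S$. Say that it \emph{touches} $\cZ^*$ if one of its points
at distance at least $\rho/2$ from the apices is $10\Delta'$-close to the image
of $\cZ^*$. We claim that then, along its whole length, $\wt\gamma$ follows a
path in $\cZ^*$ lying over the broken path of $\gamma$.

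At the place of touching, a short path in $\cZ^*$ leads to a point over the
broken path, so the claim holds there. It propagates along the parts made of
segments by Step 2 and \eqref{chart}, since only free apices are near them. While
$\gamma$ runs along a thick set, $\wt\gamma$ is close to the union of the
$\wt N$-translates of the lifted thick set. By \eqref{sep} it stays close to the
same translate. The point at which the next segment is attached is far from the
apices. Its lift near $\wt\gamma$ lies in that translate, again by \eqref{sep},
and a segment of $\cZ^*$ over the next segment starts there. This proves the
claim.

Let $\wt S$ be the set of ends of the $\ell$-lifts touching $\cZ^*$. We may
assume $|S|\ge2$, so that $\wt S$ is non-empty. It is $A^*$-invariant. An
$\ell$-lift with one end in $\wt S$ and the other over $S$ is asymptotic to a
touching one, so it touches $\cZ^*$ too. Thus $\wt S$ is a union of components
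of the graph of links over $S$. Two touching lifts of the same line pass, far
from the apices, near two points of $\cZ^*$ over one point of $\cZ$. So they
differ by an element of $K^*$. Hence $K^*$ is transitive on the lifts in $\wt S$
of each point of $S$.

Let $g$ lie in the holonomy group of a component in $\wt S$, and let $\wt p$ lie
in this component. By the above there is $g'$ in the image of $A^*$ with
$\pi_1(g')=\pi_1(g)$ and $g'\wt p=g\wt p$. As $\wt N$ acts freely on lifts,
$g=g'\in U(\wt y)$.
\end{proof}

\paragraph{Completion of the induction.}
The next lemma cuts a subgroup of $\wt G$ into subgroups of $G$ without
increasing the number of generators.

\begin{lem}\label{fold}
Let $\wt y$ be a tuple of length at most $j$ in $\wt G$. There is a tuple $z$
with $\pi_1(\wt y)\preceq\pi_1(z)$ and $U(\wt y)\le U(z)$, and a
$U(z)$-invariant subtree of $\cB$, with the following properties. The quotient
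graph of groups consists of a finite graph $\Theta$, with trivial edge groups
and trivial apex groups, and of leaves attached to it. These leaves represent
all apices with non-trivial stabilizer in $U(z)$. The tuple $z$ consists of
generating tuples $z_v$ for the groups of the sheets $v\in\Theta$ and of the
stable letters. Every vertex of valence one in $\Theta$ is a sheet with
non-empty $z_v$.
\end{lem}

\begin{proof}
Consider the tuples $z$ satisfying the first two conditions. Represent them by
finite graphs $\Theta$, as in the theory of Stallings folds. That is, the free
group on $z$ acts with trivial edge stabilizers on a tree mapping simplicially
and equivariantly to $\cB$, and the vertices over apices have trivial
stabilizers. A subdivided rose is such a representation. Choose $z$ and $\Theta$
with the least number of edges. By $({\rm I}_k)$ we may assume that all groups
$V_v=\langle z_v\rangle$ are closed in the stabilizers of their sheets.

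Suppose that two edges in different orbits have a common vertex and the same
image. Then we can fold them. If this creates a generator at an apex, replace it
by its $D$-th power, which fixes the adjacent edges, and transfer it to an
adjacent sheet. This preserves $U(z)$ and changes $\pi_1(z)$ by an enlargement.
So the fold contradicts minimality.

Suppose that $1\ne u\in V_v$ fixes the image of an edge $e$ at $v$. By minimality
the apex of $e$ has another edge $e'$. The roots of the powers of $u$ in the
apex stabilizer are transitive on the $D$ edges of $\cB$ at this apex. So some
$u^q$, $q\in\Z_{(n)}$, takes the image of $e'$ to that of $e$. Include $e$ in
the maximal subtree. If $e'$ does not separate $\Theta$, leave it out of the
subtree and multiply its letter by $u^q$. If it separates, conjugate everything
beyond it by $u^q$. Either operation preserves $U(z)$ and changes $\pi_1(z)$ by
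an automorphism of the free $\Z_{(n)}$-group. After it we can fold, a
contradiction.

So the graph of groups on $\Theta$ with vertex groups $V_v$ and trivial edge
groups is immersed. Attach to $v$ one leaf for each $V_v$-orbit of edges of
$\cB$ at $v$ with non-trivial stabilizer. As its group take the closure of this
stabilizer in the apex stabilizer. Since $V_v$ is closed, the graph of groups is
still immersed. Hence its fundamental group embeds in $\wt G$, and its tree
embeds in $\cB$ \cite{Bass}. An edge leaving this subtree has trivial
stabilizer. So this group meets the apex stabilizers only in conjugates of the
leaf groups, and it equals $U(z)$. The last assertion holds by minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind}]
\emph{The case $k=0$.} For $({\rm II}_0)$ take $T=F_m$. For $({\rm I}_0)$ take
the tuple $y$ from the proof of Lemma \ref{tower}. Its non-identity entries are
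a basis of $\cl(x)$. If $\langle x\rangle$ is $R$-generated, the first argument
of Lemma \ref{control} bounds the lengths of the at most $3m$ maximal arcs of
the core graph of $\cl(x)$. So this graph has a bounded number of edges. This
number bounds both its diameter and the number of translates of the minimal
subtree through an edge.

\emph{Proof of $({\rm II}_{k+1})$.} Discard the pieces fitted by every
connection. Enlarge the remaining tuples so that they have splittings at radius
$\rho_2$, and apply Lemma \ref{step}. Let $\Omega$ be the set of points of
$\wt G$ which fix no apex. It contains all lifts of points of $\bar G$. A point
of $\Omega$ either fixes exactly one sheet and is a point of its stabilizer, or
is hyperbolic on $\cB$. We locate it at this sheet, or at its attracting end. No
non-trivial element fixes two edges at a sheet, so distinct hyperbolic points
have distinct attracting ends. We identify the edges of $\cB$ at a sheet with
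the points $a_c$ of its stabilizer.

Fix a piece $(y,P)$ and apply Lemma \ref{fold} to its tuple $\wt y$. Put
$U=U(z)$. Take the component of links whose holonomy lies in $U$, and choose in
it a set $\wt P$ of lifts of the points of $P$. Each point of the component is
$U$-conjugate to a point of $\wt P$ or has a power in $U$. Add to the subtree of
Lemma \ref{fold} the $U$-orbits of the paths leading to the points of $\wt P$.
(If $y$ is empty, start from a sheet lying between two of these points.) We get a
subtree $\mathcal S$ containing the paths between all points of the component.

The added edges have trivial stabilizers. So $\mathcal S/U$, without the leaves
having non-trivial apex groups, is a graph $\Theta'$ obtained from $\Theta$ by
attaching at most $|P|$ finite or infinite paths. For a sheet $v\in\Theta'$ let
$P_v$ consist of representatives of the edges of $\Theta'$ at $v$ and of the
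orbits of points of $\wt P$ located at $v$. The tuple $z_v$ is empty at the new
sheets. After a conjugation, $(z_v,P_v)$ is a piece in $G$. The edges to the
omitted leaves belong to its support, since they have powers in $V_v$.

To each vertex of $\Theta'$ assign the number
$$2|z_v|+\text{valence}+\text{number of orbits of points of $\wt P$ at it}-2 ,$$
with $z_v$ empty at the apices. All these numbers are non-negative, and at a
sheet we get the complexity of $(z_v,P_v)$. By the Euler characteristic formula
their sum is at most $2|y|+|P|-2$, each end of $\Theta'$ being counted as one
point of $P$. So the total complexity has not increased. By $({\rm II}_k)$ there
is a tower $T$ over $G$ with a connection fitting all pieces $(z_v,P_v)$ obtained
from all our pieces.

Adjoin to $T$ a $D$-th root of a lift of one $a_c$ from each conjugacy class. We
get a group $T'$ with an epimorphism $\pi_2:T'\to\wt G$, and $\pi_1\pi_2$ makes
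$T'$ a tower over $\bar G$. The Bass--Serre tree $\cB'$ of this last extension
maps onto $\cB$. The map is bijective on the edges at each apex. At a sheet, the
edges over $a_c$ correspond to the lifts of $a_c$. The group $\ker\pi_2$ is
simply transitive on the edges over a given edge.

Call a path of $\cB'$ over a reduced path of $\cB$ \emph{linked} if its two edges
at each sheet are linked. If the path is to end in a point located at a sheet, we
use a lift of this point in place of the missing edge. The linked paths over a
given path form one free $\ker\pi_2$-orbit. A point of $\Omega$ located at a
sheet already has lifts, at the sheets over it. As the lifts of a hyperbolic
point we take the elements over it which translate along the linked lifts of its
axis. Link two lifts if they are the ends of a linked path. This is a connection
for $\pi_2$. Composing it with that of Lemma \ref{step}, we get a connection for
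$\pi_1\pi_2$.

It remains to show that it fits $(y,P)$. Form a graph $\mathcal K$ from the
preimage of $\mathcal S$ in $\cB'$, by splitting each sheet into one vertex for
each component of the links over the support of its piece. Each edge is attached
to the component containing it. A linked path between lifts of points of our
component is a path in $\mathcal K$. So a holonomy group of $(y,P)$ lies in the
stabilizer in $\pi_2^{-1}(U)$ of a component of $\mathcal K$.

This stabilizer acts on that component with quotient $\mathcal S/U$. It is
therefore generated by the vertex stabilizers along a lifted maximal subtree and
by one lift of each stable letter. The stabilizer of a vertex over a sheet $v$
is a holonomy group of $(z_v,P_v)$, so it lies in $\cl(\wt z_v)$ for a tuple with
$z_v\preceq\pi_2(\wt z_v)$. The stabilizer of an apex is generated by a root of an
element of an adjacent such group. Let $\wt z$ consist of the $\wt z_v$ and the
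lifted letters. Then the holonomy lies in $\cl(\wt z)$, and
$y\preceq\pi_1(z)\preceq\pi_1\pi_2(\wt z)$, as required.

\emph{Proof of $({\rm I}_{k+1})$.} We first show that every tuple $y$ of length at
most $j$ in $\bar G$ has an enlargement generating a subgroup which contains all
roots of elements of $\langle y\rangle$. Roots of finite order already lie in
$\langle y\rangle$. Apply $({\rm II}_{k+1})$ to the piece $(y,\emptyset)$, and let
$\pi$ and $\wt y$ be the resulting map and tuple. Let $p^i$ be a root of degree
$u$ of an element of $\langle y\rangle$, where $p$ is a point. The holonomy
contains $\wt p^{\,iu}$ for some lift $\wt p$. So
$\wt p^{\,i}\in\cl(\wt y)$, and $p^i\in\pi(\cl(\wt y))$. By Lemma \ref{tower}
this last group is generated by an enlargement of $y$.

Alternate this operation with Lemma \ref{nielsen} at radius $\rho_1$. If
$\langle x\rangle$ is $R$-generated, then by $(**)$ we get free tuples
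$x\preceq y_1\preceq y_2\preceq\cdots$ such that each $H_i=\langle y_i\rangle$ is
$Q_j(R)$-controlled and $H_{i+1}$ contains all roots of elements of $H_i$.

We may assume that there is $1\ne h\in\langle x\rangle$. The set controlling $H_i$
is quasiconvex and $h$-invariant, so it contains a point moved by $h$ a distance
bounded independently of $i$. The centralizer of $h$ is virtually
$\langle h\rangle$ by (A), so such points form a bounded set modulo
$\langle h\rangle$. Hence all $H_i$ are generated by subsets of one finite subset
of $\bar G$. The chain therefore stabilizes, and its last term is closed.
\end{proof}

\paragraph{Automorphisms.}
\begin{proof}[Proof of Theorem \ref{aut}]
Let $x$ be the image of the standard basis under an automorphism of $B$. We must
show that $e_x$ differs from the standard map $\F_m\to B$ by an automorphism of
$\F_m$. The tuple $x$ is regular, and it lifts to a generating tuple of some
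$G_k$. A generating $m$-tuple of $G_0$ is a basis. So it suffices to show that a
generating $m$-tuple of $\bar G=G_{k+1}$ has an enlargement which lifts to a
generating tuple of $G=G_k$.

The maps $X_k\to X_{k+1}$ are $\lambda$-Lipschitz and have $\rho_0$-dense image.
So $X_k/G_k$ has diameter $O(1)$. Also, the standard generators move some point
$o$ of $X$, and its image in $\bar X$, by less than $\Delta$. Apply Lemma
\ref{nielsen} at radius $\rho_1$. In case (ii), Lemma \ref{control} would bound
the edges by $105\Delta$, contrary to (S). So the enlargement is the image of one
block. This block generates a closed subgroup $V$ with $NV=G$, which is
$Q_j(R_*)$-controlled by a set $Z$.

After conjugating the standard generators, we may assume that $o$ is
$O(1)$-close to $Z$. Write a generator as $hv$ with $h\in N$ and $v\in V$. Lemma
\ref{fill}(b), applied to the points $o$ and $vo$, gives $h\in V$. Hence $V=G$.
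\end{proof}

\end{document}
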